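\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\E}{\mathbb{E}}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill$\blacksquare$\bigbreak}
\newcommand{\step}[2]{\par\medskip\noindent(#1) {\em #2}\par\medskip\noindent}

\title{Random spanning trees and excluded series-parallel minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if a connected weighted graph excludes a fixed series-parallel graph as a minor, then it has a random spanning tree that stretches every distance by only a constant factor in expectation. This determines exactly which minor-closed classes embed into random trees with bounded distortion. As a special case, it proves the conjecture of Borradaile, Chambers, Eppstein, Maxwell and Nayyeri that graphs of bounded path-width have spanning trees of bounded average stretch.
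\end{abstract}

\section{Introduction}

All graphs here are finite and simple, unless we say otherwise. A {\em weighted graph} $(G,w)$ is a graph with a positive real length $w(e)$ on each edge, and for a subgraph $F$ of $G$, $\dist_F$ denotes distance in $F$ with these lengths. A {\em spanning forest} of $G$ consists of a spanning tree of each component. Let $\str(G,w)$ be the least $D\ge 1$ for which there is a random spanning forest $T$ with
$$\E\,\dist_T(u,v)\le D\,w(uv)\quad\text{for every edge $uv$ of $G$}.$$
We say that such a random forest {\em has stretch $D$}. Summing along a shortest path gives $\E\,\dist_T(u,v)\le D\dist_G(u,v)$ for all $u,v$. Let $\str(G)$ be the supremum of $\str(G,w)$ over all $w$. A weaker requirement is that $(G,w)$ {\em embeds into random trees with distortion $D$}: now $T$ may be any weighted tree containing $V(G)$, provided that it {\em dominates} $G$, that is, $\dist_T\ge \dist_G$ on $V(G)$.

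Connected $n$-vertex weighted graphs embed into random trees with distortion $O(\log n)$~\cite{frt}, and Hajiaghayi~\cite{haj} recently proved that $\str(G)=O(\log n)$, as conjectured by Alon, Karp, Peleg and West~\cite{akpw}. For which graphs can $\log n$ be replaced by a constant?

There is a well-known obstruction. Let $N_0$ be a single edge, and obtain $N_{d+1}$ from $N_d$ by replacing each edge with two paths of length two. These are the {\em diamond graphs}. They are {\em series-parallel}, that is, they have no $K_4$ minor. Gupta, Newman, Rabinovich and Sinclair~\cite{gnrs} showed:

\begin{thm}\label{lower}
Give the edges of $N_d$ length one. For every tree $T$ that dominates $N_d$, the average of $\dist_T(u,v)$ over the edges $uv$ of $N_d$ is $\Omega(d)$.
\end{thm}

On the positive side, there are two main families. Outerplanar graphs~\cite{gnrs}, and more generally $k$-outerplanar graphs~\cite{cgnrs}, embed into random trees with bounded distortion. Emek~\cite{emek} obtained spanning trees for them, and Chang, Conroy, Eliot, Le and Vinayak~\cite{onion} recently made the distortion for dominating trees polynomial in $k$. Second, Lee and Sidiropoulos~\cite{ls} proved that graphs of path-width $k$ embed into random trees with distortion $(4k)^{k^3+1}$. Their trees need not be subgraphs, and Borradaile, Chambers, Eppstein, Maxwell and Nayyeri~\cite{bcemn} proposed:

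\begin{thm}\label{conj}
{\bf Conjecture:} For every $k$ there exists $D$ such that every connected graph of path-width at most $k$, with unit lengths, has a random spanning tree of stretch $D$, and hence a spanning tree whose average stretch over the edges is at most $D$.
\end{thm}

They proved this for bounded bandwidth, and proved the statement about average stretch for bounded cutwidth. We will prove the conjecture, with arbitrary lengths, and with a bound that improves that of~\cite{ls}:

\begin{thm}\label{pw}
If $G$ has path-width at most $k$, then $\str(G)\le 19^k$.
\end{thm}

But path-width is not the real boundary. Our main result says that the diamond graphs are the only obstruction.

\begin{thm}\label{main}
For every series-parallel graph $H$ there exists $D$ such that $\str(G)\le D$ for every graph $G$ with no $H$ minor.
\end{thm}

This covers both families above, and many classes that lie in neither, such as the graphs with no $K_{2,t}$ minor for large $t$, and the graphs that exclude a large outerplanar graph. The constant $D$ that we obtain is large, and we have not tried to optimize it. From \ref{lower} and \ref{main} we obtain at once:

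\begin{thm}\label{equiv}
For a minor-closed class $\mathcal C$ of graphs, the following are equivalent:
\begin{itemize}
\item some series-parallel graph is not in $\mathcal C$;
\item $\str(G)$ is bounded over $G\in\mathcal C$;
\item the connected members of $\mathcal C$, with arbitrary lengths, embed into random trees with bounded distortion;
\item the connected members of $\mathcal C$, with unit lengths, have spanning trees of bounded average stretch.
\end{itemize}
\end{thm}

We mention two consequences. First, by \ref{lower}, \ref{main} and~\cite{haj}, the worst stretch of the $n$-vertex members of a minor-closed class is either $O(1)$ or $\Theta(\log n)$. Second, the earthmover (1-Wasserstein) metrics over the connected weighted members of a minor-closed class embed into $L_1$ with bounded distortion if and only if the class omits a series-parallel graph. Indeed, an embedding into random trees yields such an $L_1$ embedding with the same distortion~\cite{charikar}, while for the diamond graphs the distortion is unbounded~\cite{bgs}.

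Our method comes from a paper of Nguyen, Scott and Seymour~\cite{nss} on a different problem, that of making a quasi-isometry additive. They solve their problem along a geodesic that passes near every bag of a path-decomposition, and use induction on what is far from the geodesic. Then they make the edges between the two regions long, so that a path which changes region has already paid for the error this causes. We use the same plan, but for \ref{main} the geodesic is replaced by a more general ``skeleton''.

Some other precedents should be mentioned. Geodesics were deleted to reduce path-width in~\cite{afgn}, and are kept inside the tree in~\cite{haj}. Replacing part of a graph by a random tree and then simplifying the result is the peeling method of~\cite{cgnrs,ls09}. Chudnovsky, Codsi, Divoux, Seymour and Yepremyan~\cite{rough} recently showed that 2-connected series-parallel graphs excluding a series-parallel minor have decompositions of bounded height into outerplanar graphs and their duals, and they also treat tree-width three. A similar pair of cases appears in our sections 4 and 5, but we do not use their results.

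\section{Building a tree around a geodesic}

We start with three simple facts.

\begin{thm}\label{basic}
Let $G$ be a graph.
\begin{itemize}
\item Suppose that $L$ is a random spanning subgraph of $(G,w)$, with $\E\,\dist_L(u,v)\le a\,w(uv)$ for each $uv\in E(G)$, and that always $\str(L,w)\le b$. Then $\str(G,w)\le ab$.
\item $\str(G)$ is the maximum of $\str(B)$ over the blocks $B$ of $G$.
\item If $G'$ is a minor of $G$ then $\str(G')\le\str(G)$.
\end{itemize}
\end{thm}
\Proof
For the first bullet, choose $L$ and then a random spanning forest of $L$. The second is clear. For the third, it is enough to delete or contract one edge $e$, which we may assume is not a bridge. Let lengths be given on the smaller graph, and copy them to $G\setminus e$. Give $e$ length $t$, and let $T$ be a random spanning forest of $G$ with stretch $\str(G)$.

As $t\to\infty$, the expected distance in $T$ between the ends of $e$ stays bounded, so $\Pr(e\in T)\to0$. Conditioning on $e\notin T$ and taking the limit handles deletion. As $t\to0$, that expected distance tends to zero, so $\Pr(e\notin T)\to 0$. Conditioning on $e\in T$ and contracting $e$ handles contraction. This completes the proof of \ref{basic}.~\bbox

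The next result is the tool that drives every induction in the paper.

\begin{thm}\label{apex}
If $z$ is a vertex of $G$, then $\str(G)\le 9\str(G\setminus z)$.
\end{thm}
\Proof
Replace $G\setminus z$ by a random spanning forest, keeping all edges at $z$. By \ref{basic}, it is enough to prove that $\str(G,w)\le 9$ when $R=G\setminus z$ is a tree and $z$ is adjacent to all its vertices. Root $R$ anywhere. Working up from the leaves, let $\delta(x)$ be the minimum of $w(xz)$ and the numbers $w(xy)+\delta(y)$ over the children $y$ of $x$. Choose an edge $xz$ or $xy$ attaining the minimum, and call it the {\em preferred} edge of $x$.

Now each vertex of $R$ picks an edge, from the root down. The root picks its preferred edge. A vertex $y$ with parent $x$ tosses an independent coin, which shows heads with probability
$$p_y=\frac{2w(xy)}{2w(xy)+\delta(y)}.$$
If $x$ picked $xy$, or the coin shows heads, then $y$ picks its preferred edge; otherwise $y$ picks $xy$. No edge is picked twice, so following the picks leads from any vertex to $z$, and the picked edges form a spanning tree $T$. Let $\Lambda(x)=\dist_T(x,z)$. If $x$ picks its preferred edge, then $\Lambda(x)=\delta(x)$.
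\step{1}{$\E\,\Lambda(y)\le 3\delta(y)$ for each $y\in V(R)$.}
This holds for the root. Let $y$ have parent $x$, and write $a=w(xy)$ and $\delta=\delta(y)$. Inductively $\E\,\Lambda(x)\le 3\delta(x)\le 3(a+\delta)$. On heads $\Lambda(y)=\delta$. On tails $\Lambda(y)\le\Lambda(x)+a$, since then $xy\in E(T)$. The coin of $y$ is independent of $\Lambda(x)$, so
$$\E\,\Lambda(y)-\delta\le(1-p_y)(4a+2\delta)=2\delta,$$
and (1) follows.

\bigskip
Since $\delta(y)\le w(yz)$, (1) deals with the edges at $z$. With notation as above, the edge $xy$ is absent from $T$ only on heads, and so
$$\E\,\dist_T(x,y)\le a+p_y(\E\,\Lambda(x)+\delta)\le a+p_y(3a+4\delta)\le 9a.$$
This completes the proof of \ref{apex}.~\bbox

Recall that $G$ has {\em path-width} at most $k$ if there is a sequence of sets of at most $k+1$ vertices, called bags, such that each edge lies within a bag, and each vertex lies in a nonempty consecutive run of bags.

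\bigskip
\noindent{\bf Proof of \ref{pw}.}\ \
We use induction on $k$, the case $k=0$ being trivial. We may assume that $(G,w)$ is connected and the bags are nonempty. Let $P$ be a shortest path between a vertex of the first bag and a vertex of the last. It meets every bag, so $G\setminus V(P)$ has path-width at most $k-1$. Contract $P$ to one vertex, keeping the shortest edge from each parallel class. By \ref{apex}, the resulting graph has a random spanning tree $T'$ with stretch $9\cdot19^{k-1}$. The edges of $T'$ and $P$ form a spanning tree $T$ of $G$.

Let $uv\in E(G)$, and let $t$ be the distance in $T'$ between the images of $u,v$. The path of $T$ between $u,v$ consists of edges outside $P$, of total length $t$, and at most one subpath of $P$. That subpath is a shortest path of $G$, so it has length at most $t+w(uv)$. Hence $\E\,\dist_T(u,v)\le(18\cdot19^{k-1}+1)w(uv)$. This completes the proof of \ref{pw}.~\bbox

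Here is the plan for \ref{main}. We call certain subgraphs ``cores''; they will be those that contain a given series-parallel graph in a robust way. Inductively, subgraphs without cores have bounded stretch. In place of $P$ we choose a set $S$ of vertices, the skeleton, which comes close to every core, relative to the size of that core. In section 3 we use the inductive hypothesis to attach the rest of the graph to $S$, reducing the problem to a minor of $G$ in which every vertex contains a core. In sections 4 and 5 we deduce that the stretch is bounded if $G$ does not have three cores in parallel, and also if it does not have three cores in series. Since the diamond graphs are built by series and parallel compositions, these two steps suffice, as we show in section 6.

Each step rests on one base case. The first combines the greedy spanner~\cite{greedy} with the argument for outerplanar graphs in~\cite{gnrs}.

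\begin{thm}\label{outer}
If every subgraph of $G$ with girth at least $14$ is outerplanar, then $\str(G)\le 39$.
\end{thm}
\Proof
Examine the edges in nondecreasing order of length, and keep $uv$ unless the edges already kept include a path between $u,v$ of length at most $13w(uv)$. Let $L$ be the resulting spanning subgraph. By considering the last edge kept, we see that every cycle of $L$ is more than $14$ times as long as each of its edges. So $L$ has girth at least $14$, and is outerplanar. By \ref{basic}, it is enough to find a random spanning tree of stretch $3$ in each block of $L$.

Such a block can be built from an edge by repeatedly adding a new path $P$ between the ends of an existing edge $ab$; and then $w(P)>13w(ab)$. From each such path, independently, delete one edge, choosing $uv$ with probability $w(uv)/w(P)$. This leaves a spanning tree $T$. By induction along the construction,
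$$\E\,\dist_T(u,v)\le w(uv)+\frac{w(uv)}{w(P)}\big(w(P)+3w(ab)\big)\le 3w(uv).$$
This completes the proof of \ref{outer}.~\bbox

A {\em doubled tree} is the Cartesian product $R\,\square\, K_2$, where $R$ is a tree. The edge joining the two copies of a vertex is a {\em rung}, and the two copies of an edge are {\em rails}.

\begin{thm}\label{doubled}
Every minor $G$ of a doubled tree satisfies $\str(G)\le19$.
\end{thm}
\Proof
We may assume that $G=R\,\square\, K_2$. Add to $R$ a vertex $z$ adjacent to all of $V(R)$. Give $xz$ the length of the rung at $x$, and give $xy\in E(R)$ the total length of its two rails. By \ref{apex} this graph has a random spanning tree $T'$ of stretch $9$. Let $T$ consist of the rung at $x$ for each $xz\in E(T')$, both rails of each edge of $R$ in $T'$, and the shorter rail of every other edge of $R$ (with ties broken in advance).

Each component of $T'\setminus z$ gives a subtree of $G$, and these subtrees are joined by single rails in the pattern of a tree. So $T$ is a spanning tree. The two copies of $x$ have distance $\dist_{T'}(x,z)$ in $T$, which deals with the rungs. Let $e$ be the longer rail of $xy$. If $e\notin E(T)$, its ends have distance in $T$ at most
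$$\dist_{T'}(x,z)+\dist_{T'}(y,z)+w(e)=\dist_{T'}(x,y)+w(e).$$
Since $\E\,\dist_{T'}(x,y)\le18w(e)$, this completes the proof of \ref{doubled}.~\bbox

\section{Attaching the graph to a skeleton}

Balls and diameters in this section are measured with $\dist_G$, and balls are closed. We need a theorem of Liu~\cite{liu}, proved independently by Distel~\cite{distel}: weighted graphs with an excluded minor have Assouad--Nagata dimension at most two. We use the following immediate consequence.

\begin{thm}\label{cover}
For every graph $H$ there exists $c\ge1$ such that, for every weighted graph $(G,w)$ with no $H$ minor and every $r>0$, there is a partition of $V(G)$ into sets of diameter at most $cr$, such that each ball of radius $r$ meets at most three of them.
\end{thm}

Let $(G,w)$ be connected and $\emptyset\ne S\subseteq V(G)$. An {\em $S$-forest} is a forest $F\subseteq G$ with vertex set $V(G)$, each component of which has exactly one vertex in $S$. We write $\rho(v)$ for the vertex of $S$ in the component containing $v$. For each edge $uv$ of $G$, define
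$$\ell_F(uv)=\begin{cases}\dist_F(u,v)&\text{if }\rho(u)=\rho(v),\\ \dist_F(u,S)+w(uv)+\dist_F(v,S)&\text{otherwise.}\end{cases}$$
The second expression is an upper bound for $\ell_F(uv)$ in both cases.

The next result is a spanning-forest relative of the random retractions in~\cite{leenaor,ls09,englert,onion}. As there, we cut the graph at a scale proportional to the distance from $S$; and we form the pieces using random shifts, as in~\cite{mpx}. It is important that $C$ does not depend on $\varepsilon$.

\begin{thm}\label{attach}
For every graph $H$ there exists $C$ such that for all $\varepsilon>0$ and $D\ge1$ there exists $D'$ with the following property. Let $(G,w)$ be connected with no $H$ minor, let $\emptyset\neq S\subseteq V(G)$, and put $f(v)=\dist_G(v,S)$. Suppose that $\str(G[X])\le D$ whenever $X$ lies in the ball of radius $\varepsilon f(v)$ about some $v\notin S$. Then there is a random $S$-forest $F$ such that
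\begin{itemize}
\item $\dist_G(v,\rho(v))\le Cf(v)$ for every vertex $v$, with probability one; and
\item $\E\,\ell_F(uv)\le D'w(uv)$ for every edge $uv$.
\end{itemize}
\end{thm}
\Proof
Let $c$ be as in \ref{cover}, and set $b=3c+4$, $C=4b+1$ and $\eta=\min(1,\varepsilon/b)$. Choose $\theta\in[0,1)$ uniformly at random. For each integer $i$, let
$$h_i=(1+\eta)^{i+\theta},\qquad\delta_i=h_{i+1}-h_i=\eta h_i,\qquad A_i=\{v:h_i\le f(v)<h_{i+1}\}.$$
We call the sets $A_i$ {\em layers}. Each $v\in A_i$ satisfies
$$\sum_{j\le i}\delta_j=h_{i+1}\le2f(v)\qquad\text{and}\qquad f(v)\le2\delta_i/\eta.\eqno(*)$$
For each $v\notin S$, fix a neighbour $p(v)$ with $f(v)=f(p(v))+w(vp(v))$. Call $x\in A_i$ an {\em exit} of $A_i$ if $p(x)\notin A_i$. By iterating $p$, each vertex of $A_i$ reaches an exit along a path of $G[A_i]$ of length less than $\delta_i$.

For each nonempty layer $A_i$, take a partition as in \ref{cover} with $r=3\delta_i$. For each of its parts $U$, choose $\xi_U\in[0,\delta_i]$ uniformly and independently. For $v\in A_i$, let $g_U(v)$ be $\xi_U$ plus the distance in $G[A_i]$ from $v$ to the set of exits of $A_i$ in $U$ (this may be infinite). Assign $v$ to the part $U$ that minimizes $g_U(v)$. The minimum is at most $2\delta_i$, and almost surely there are no ties. The vertices of $A_i$ assigned to one part form a {\em cell}.
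\step{1}{Let $X\subseteq A_i$ be a cell. Each vertex of $X$ is joined to an exit by a path of $G[X]$ of length at most $2\delta_i$. Moreover, $X$ has diameter at most $b\delta_i$, and $\str(G[X])\le D$.}
Let $v$ be assigned to $U$, and follow a shortest path of $G[A_i]$ from $v$ to the exits in $U$. Along it, $g_U$ decreases at least as fast as any other $g_{U'}$, so the path stays in $X$. Consequently $X$ has diameter at most $3c\delta_i+4\delta_i=b\delta_i\le\varepsilon f(v)$, and (1) follows.
\step{2}{Let $uv$ be an edge, let $m=\max(f(u),f(v))$, and let $q$ be the probability that no cell contains both $u,v$. Then $qm\le28w(uv)/\eta$.}
Write $a=w(uv)$. We may assume that $m>2a$, so $f(u),f(v)\ge m/2$. The probability that $u,v$ lie in different layers is at most
$$\frac{|\ln f(u)-\ln f(v)|}{\ln(1+\eta)}\le\frac{4a}{\eta m}.$$
Now fix $\theta$ such that $u,v\in A_i$. By $(*)$, it is enough to show that they lie in different cells with probability at most $12a/\delta_i$; so we may assume that $a\le\delta_i$. If $u,v$ are assigned to different parts $U,U'$, then $|g_U(u)-g_{U'}(u)|\le2a$, and both parts meet the ball of radius $3\delta_i$ about $u$. There are at most three such pairs of parts, and for each, the inequality has probability at most $4a/\delta_i$. So (2) holds.

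\bigskip
Condition on $\theta$ and the cells. For each cell $X\subseteq A_i$, add to $G[X]$ a new vertex $z$, joined to every exit in $X$ by an edge of length $\delta_i$. (These edges play the role of the long boundary edges of~\cite{nss}.) By (1) and \ref{apex}, this graph is connected, and has a random spanning tree $T_X$ of stretch $9D$. Choose these trees independently. In each of them, replace every edge $xz$ by $xp(x)$, and let $F$ have vertex set $V(G)$ and all the resulting edges.

From any vertex of a cell $X$ we can follow $T_X$ towards $z$, and so reach a lower layer or $S$. Since $F$ has $|V(G)\setminus S|$ edges, it follows that $F$ is an $S$-forest. Let $D_1=54D+4/\eta$.
\step{3}{Every vertex $v$ satisfies $\dist_G(v,\rho(v))\le Cf(v)$; and, given $\theta$ and the cells, $\E\,\dist_F(v,S)\le D_1f(v)$.}
We may assume that $v\in A_i$. The path of $F$ from $v$ to $S$ passes through at most one cell of each layer $A_j$ with $j\le i$. Suppose it enters its $t$th cell at $y_t$ and leaves from $x_t$; thus $y_1=v$ and $y_{t+1}=p(x_t)$. By (1) and $(*)$, $\sum_t\dist_G(y_t,x_t)\le2bf(v)$. Also
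$$\sum_tw(x_ty_{t+1})=\sum_t\big(f(x_t)-f(y_{t+1})\big)=f(v)+\sum_t\big(f(x_t)-f(y_t)\big)\le(2b+1)f(v).$$
Adding gives the first assertion.

Whether and where the path enters $A_j$ depends only on the trees in higher layers. By (1), the vertex of entry has distance at most $3\delta_j$ from $z$, so the expected length of the part in $A_j$ is at most $27D\delta_j$. The edge leaving $A_j$ has length at most $2\delta_j/\eta$, by $(*)$. Summing over $j\le i$ and using $(*)$ gives (3).

\bigskip
Finally, let $uv$ be an edge. By (2) and (3), the event that no cell contains both $u,v$ contributes at most $(1+56D_1/\eta)w(uv)$ to $\E\,\ell_F(uv)$. Suppose instead that $u,v$ lie in a cell $X\subseteq A_i$. Condition also on $T_X$, and let $t=\dist_{T_X}(u,v)$. If the path of $T_X$ between $u,v$ avoids $z$, then $\ell_F(uv)=t$. Otherwise it uses two edges $xz,x'z$, so $t\ge2\delta_i$, and
$$\ell_F(uv)\le w(uv)+t+\dist_F(x,S)+\dist_F(x',S).$$
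The path of $F$ from $p(x)$ to $S$ is independent of $T_X$. So by (3) and $(*)$, the conditional expectation of $\dist_F(x,S)$ is at most
$$w(xp(x))+D_1f(p(x))\le D_1f(x)\le2D_1\delta_i/\eta\le D_1t/\eta,$$
and similarly for $x'$. Since $\E\,t\le9Dw(uv)$, the case of a common cell contributes at most $\big(1+9D(1+2D_1/\eta)\big)w(uv)$. This completes the proof of \ref{attach}.~\bbox

From now on, $G$ comes with a set of 2-connected subgraphs, called {\em cores}. (A 2-connected graph has at least three vertices.) The cores of a subgraph of $G$ are those that it includes, and it is {\em core-free} if there are none. A set $X\subseteq V(G)$ is {\em connected} if $G[X]$ is connected. A {\em core partition} is a partition of $V(G)$ into connected sets, each including the vertex set of a core. Its {\em quotient} is the simple graph obtained by contracting each part to a vertex.

\begin{thm}\label{skeleton}
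For every graph $H$ and $D\ge1$ there exists $D'$ with the following property. Let $G$ be connected with no $H$ minor, and suppose that
\begin{itemize}
\item every core-free subgraph $G'$ of $G$ has $\str(G')\le D$; and
\item for every core partition, each subgraph of its quotient with girth at least $14$ is outerplanar.
\end{itemize}
Then $\str(G)\le D'$.
\end{thm}
\Proof
We may assume that there is a core. Fix $w$, let $C$ be as in \ref{attach}, and put $\lambda=C+1$. For each vertex $v$, let $r(v)>0$ be the least radius of a ball about $v$ that includes the vertex set of a core. We choose $S$ as in the Vitali covering lemma: examine the vertices in nondecreasing order of $r$, and select $v$ if its distance from every vertex already selected is more than $\lambda r(v)$. Then
$$\dist_G(v,S)\le\lambda r(v)\ \text{ for all }v,\qquad\dist_G(s,s')>\lambda r(s)\ \text{ for all distinct }s,s'\in S.$$
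By the first inequality, the ball of radius $\dist_G(v,S)/(2\lambda)$ about $v$ induces a core-free subgraph. So \ref{attach} applies with $\varepsilon=1/(2\lambda)$. Let $F$ be the random $S$-forest that it provides.

If $s\in S$ and $\dist_G(s,v)\le r(s)$, then $\dist_G(s,\rho(v))\le(1+C)r(s)$, and so $\rho(v)=s$ by the second inequality. Thus the vertex sets of the components of $F$ form a core partition. Let $Q$ be its quotient, with vertex set $S$. Represent each edge $ss'$ of $Q$ by an edge $e$ of $G$ between the corresponding parts with $\ell_F(e)$ minimum, and give $ss'$ length $\ell_F(e)$. By \ref{outer}, $Q$ has a random spanning tree $T'$ of stretch $39$.

Adding to $F$ the representatives of the edges of $T'$ gives a spanning tree $T$ of $G$, with $\dist_T\le\dist_{T'}$ on $S$. Every edge $uv$ of $G$ satisfies
$$\dist_T(u,v)\le\ell_F(uv)+\dist_{T'}(\rho(u),\rho(v)).$$
Given $F$, the right side has expectation at most $40\ell_F(uv)$. The second bullet of \ref{attach} now completes the proof of \ref{skeleton}.~\bbox

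\section{Excluding three cores in parallel}

To {\em replace} an edge $uv$ of a graph by a core $K$ is to delete $uv$ and add $K$, where $K$ contains $u,v$ and no other vertex of that graph. A {\em link} is a subgraph of $G$ that can be obtained from a path by replacing one edge by a core. (The replaced edge need not belong to $G$.) Its {\em ends} are the ends of the path, and its other vertices form its {\em interior}. A {\em theta} is the union of three links with the same ends and with pairwise disjoint interiors.

Suppose that $A,B$ are disjoint connected sets, and that three links each have one end in $A$ and one in $B$, with interiors disjoint from each other and from $A\cup B$. Then there is a theta, because the links can be extended within $A$ to a common end, and likewise within $B$.

For $K,Z\subseteq V(G)$, a {\em $K$--$Z$ path} is a path, possibly with no edges, that meets $K$ in exactly its first vertex and $Z$ in exactly its last. We use the same term when $K$ is a subgraph. We need a theorem of Perfect~\cite{perfect}:

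\begin{thm}\label{matroid}
The sets of last vertices of families of disjoint $K$--$Z$ paths are the independent sets of a matroid on $Z$.
\end{thm}

Call $z\in Z$ {\em reachable} if $\{z\}$ is independent. If $a,b$ are reachable, $\{a,b\}$ is dependent, and a set $Z'$ containing them has rank at least two, then some $z\in Z'$ makes both $\{a,z\}$ and $\{b,z\}$ independent pairs. In particular, if two disjoint sets each contain a reachable vertex and their union has rank at least two, then some independent pair meets both.

\begin{thm}\label{parallel}
For every graph $H$ and $D\ge1$ there exists $D'$ with the following property. If $G$ has no $H$ minor and no theta, and every core-free subgraph $G'$ of $G$ has $\str(G')\le D$, then $\str(G)\le D'$.
\end{thm}
\Proof
By \ref{basic} we may assume that $G$ is 2-connected, and it is enough to check the second hypothesis of \ref{skeleton}. Suppose that the quotient of some core partition has a non-outerplanar subgraph of girth at least $14$. This includes a subdivision of $K_{2,3}$ or $K_4$, and hence, since it has no triangle, a subdivision of $K_{2,3}$. Of the three paths of this subdivision, the two longest have at least seven edges each.

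By merging parts, we obtain a partition of $V(G)$ into connected sets
$$A,\ B,\ X,\ Y_1,\ldots,Y_m,\ Y_1',\ldots,Y_n'\qquad(m,n\ge6),$$
each including a core, such that consecutive sets are joined by an edge in each of the sequences $(A,X,B)$, $(A,Y_1,\ldots,Y_m,B)$ and $(A,Y_1',\ldots,Y_n',B)$.
\step{1}{There is such a partition with $m=n=3$ instead, and with a link from $A$ to $B$ whose interior lies in $X$.}
Let $K$ be a core in $X$, and consider the matroid of $K$--$(V(G)\setminus X)$ paths. Its rank is at least two, since $G$ is 2-connected; and there are reachable vertices $a\in A$ and $b\in B$. Suppose that no independent pair meets both $A$ and $B$. Then there exists $z\notin A\cup B$ such that $\{a,z\}$ and $\{b,z\}$ are independent. Since $m,n\ge 6$, by the symmetries we may assume that $z\in Y_j$ with $j\ge4$. In either case, move into $B$ all the sets $Y_i,Y_i'$ with $i\ge4$. Now some independent pair meets both $A$ and $B$, and its two paths together with $K$ form the required link. So (1) holds.

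\bigskip
Take the partition from (1), and let $Y=Y_1\cup Y_2\cup Y_3$.
\step{2}{There is a link from $A$ to $B$ whose interior lies in $Y$.}
Suppose not. Obtain $G'$ from $G[A\cup Y\cup B]$ by contracting $A,B$ to vertices $a,b$. There is a path $P$ of $G'$ between $a,b$ that meets each of $Y_1,Y_2,Y_3$. For $j=1,2,3$ let $K_j$ be a core in $Y_j$. There are no two disjoint $K_j$--$\{a,b\}$ paths in $G'$, so by Menger's theorem some vertex $c_j$ meets all such paths. Since $Y$ is connected and contains neighbours of both $a$ and $b$, we have $c_j\in Y$.

Let $W_j$ be the vertex set of the component of $G'\setminus c_j$ that includes $K_j\setminus c_j$. It contains neither $a$ nor $b$, and its only neighbour in $G'$ is $c_j$; so it is disjoint from $P$. The connected set $Y_j$ meets both $W_j$ and $P$, and so $c_j\in Y_j$. For $i\ne j$, the connected set $Y_i$ meets $P$ and avoids $c_j$, and so is disjoint from $W_j$. Hence $W_j\subseteq Y_j$.

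It follows that $Y^*=Y\setminus(W_1\cup W_2\cup W_3)$ is connected and contains $c_1,c_2,c_3$. The set $V(G)\setminus Y$ is also connected. In $G$, the matroid of $K_j$--$(V(G)\setminus W_j)$ paths has rank at least two. The vertex $c_j$ is reachable, and every other reachable vertex lies outside $Y$. Extending $\{c_j\}$ to an independent pair, we obtain a link from $Y^*$ to $V(G)\setminus Y$ with interior in $W_j$. These three links give a theta, a contradiction. So (2) holds.

\bigskip
In the same way there is a link from $A$ to $B$ with interior in $Y_1'\cup Y_2'\cup Y_3'$. With the links from (1) and (2), this gives a theta, a contradiction. This completes the proof of \ref{parallel}.~\bbox

\section{Excluding three cores in series}

A {\em necklace} is a subgraph of $G$ that can be obtained from a cycle by replacing three of its edges, in turn, by cores. Our aim in this section is the companion to \ref{parallel}:

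\begin{thm}\label{series}
For every graph $H$ and $D\ge1$ there exists $D'$ with the following property. If $G$ has no $H$ minor and no necklace, and every core-free subgraph $G'$ of $G$ has $\str(G')\le D$, then $\str(G)\le D'$.
\end{thm}

We will cut $G$ along 2-vertex cuts, apply \ref{skeleton} to each piece, and reassemble the results inside a doubled tree. First we need a way to find necklaces.

\begin{thm}\label{three}
Let $K_1,K_2,K_3$ be pairwise disjoint cores. Suppose that every two of them are joined by three disjoint paths, and also by a path that avoids the third core. Then there is a necklace.
\end{thm}
\Proof
It is enough to find three disjoint paths, one joining each two of the cores, with no internal vertices in the cores. The matroid of $K_3$--$V(K_1\cup K_2)$ paths has rank at least three, and has reachable vertices in both $K_1$ and $K_2$. So some independent triple meets both. By symmetry we may assume that two of its paths $P,P'$ end in $K_1$, and the third path $Q$ ends in $K_2$. Let $p,p'$ be the ends of $P,P'$ in $K_3$, and put
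$$Z=V(K_1\cup K_3\cup P\cup P'),\qquad Z_1=Z\setminus V(K_3),\qquad Z_3=V(K_3)\setminus\{p,p'\}.$$
The matroid of $K_2$--$Z$ paths has rank at least three. The path $Q$ gives a reachable vertex in $Z_3$, and a path from $K_2$ to $K_1$ avoiding $K_3$ gives one in $Z_1$.

We claim that there is an independent pair $\{x,y\}$, with $x\in Z_1$ and $y\in V(K_3)$, disjoint from one of $P,P'$. If $Z_1\cup Z_3$ has rank at least two, take an independent pair meeting both $Z_1$ and $Z_3$. Otherwise $\{x,p,p'\}$ is independent for any reachable $x\in Z_1$, and one of $\{x,p\},\{x,p'\}$ will do.

Say $x,y\notin V(P')$, and take disjoint $K_2$--$Z$ paths to $x$ and $y$. If $x\in V(P)$, extend the first along $P$ to $K_1$. These two paths and $P'$ are as required. This completes the proof of \ref{three}.~\bbox

We also use two classical results. The first is due to Lov\'asz~\cite[Problem 6.67]{lovasz}.

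\begin{thm}\label{lovasz}
In a 3-connected graph, any three pairwise disjoint edges lie in a common cycle, unless deleting them disconnects the graph.
\end{thm}

The second is Tutte's decomposition~\cite{tutte,ce}; see also~\cite[Section 8.3]{oxley}. A {\em 2-separation} of $G$ is a pair of edge-disjoint subgraphs with union $G$, each with at least two edges, and with exactly two common vertices. A {\em bond} is a loopless multigraph with two vertices and at least three edges.

\begin{thm}\label{tutte}
For every 2-connected graph $G$ there are a tree $\tau$ and multigraphs $\Gamma_x$ $(x\in V(\tau))$ with $V(\Gamma_x)\subseteq V(G)$, each a cycle, a bond or a 3-connected graph, such that:
\begin{itemize}
\item each edge of $G$ lies in exactly one $\Gamma_x$, and the other edges of $\Gamma_x$, called {\em virtual}, correspond bijectively to the edges of $\tau$ at $x$;
\item for $xy\in E(\tau)$, the edges of $G$ in the two components of $\tau\setminus xy$ form a 2-separation; its two {\em sides} meet in the ends of the corresponding virtual edges, and each side is 2-connected once these two vertices are made adjacent;
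\item $G$ is obtained from $\Gamma_x$ by substituting for each virtual edge the corresponding side away from $x$; these sides and the edges of $G$ in $\Gamma_x$ are the {\em branches} at $x$;
\item every other 2-separation of $G$ arises by partitioning the branches at some $x$ for which $\Gamma_x$ is a cycle or a bond.
\end{itemize}
\end{thm}

\noindent{\bf Proof of \ref{series}.}\ \
We may assume that $G$ is 2-connected; take a decomposition as in \ref{tutte}. Call an edge of $\tau$ {\em heavy} if both its sides include a core. An edge of $\tau$ between two heavy edges is heavy, so the heavy edges form a subtree $\tau_0$. (If there are none, let $\tau_0$ be any one vertex of $\tau$.) For $x\in V(\tau_0)$, let $M_x$ be the set of virtual edges of $\Gamma_x$ that correspond to heavy edges. Let $G_x$ consist of $V(\Gamma_x)$ and the branches at $x$ that do not correspond to members of $M_x$. Each edge of $G$ lies in exactly one $G_x$.

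Let $D_1$ be the constant given by \ref{skeleton} for $H$ and $D$.
\step{1}{$\str(G_x)\le D_1$ for each $x\in V(\tau_0)$.}
By \ref{skeleton}, it is enough to show that no core partition of a component of $G_x$ has a cycle in its quotient. Suppose that one does, and take cores from three parts on the cycle. Every two of them are joined by a path avoiding the third. By \ref{three}, some two of them, say $K,K'$, are not joined by three disjoint paths in $G$. By Menger's theorem they lie on opposite sides of a 2-separation of $G$.

We claim that they lie on opposite sides of an edge of $\tau$. We may assume that the 2-separation partitions the branches at $y$, where $\Gamma_y$ is a cycle or a bond. A 2-connected subgraph that does not lie in a single branch at $y$ contains all of $V(\Gamma_y)$. Since $K,K'$ are disjoint, one of them lies in a single branch; and the other has no edge in that branch. This proves the claim. The edge of $\tau$ that we have found is heavy, which is impossible since $K,K'$ both lie in $G_x$. So (1) holds.
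\step{2}{For each $x\in V(\tau_0)$, one of the following holds:
\begin{itemize}
\item some vertex $v_x$ of $\Gamma_x$ is incident with every edge of $M_x$;
\item $M_x$ consists of two disjoint edges; or
\item $M_x$ consists of three disjoint edges, $G_x$ has exactly two components, and each edge of $M_x$ has an end in both.
\end{itemize}}
The branch corresponding to an edge of $M_x$ includes a core, and hence includes a link between the ends of that edge. Every other branch includes a path between the ends of its edge. Since there is no necklace, no cycle of $\Gamma_x$ contains three edges of $M_x$. This settles the case of a cycle, and the case of a bond is trivial; so let $\Gamma_x$ be 3-connected.

Suppose that $uv,vu'$ are distinct edges of $M_x$. Since $\Gamma_x\setminus v$ is 2-connected, each of its edges lies in a path of $\Gamma_x\setminus v$ between $u,u'$. So none of its edges is in $M_x$, and the first bullet holds. We may therefore assume that $M_x$ is a matching of size at least three. By \ref{lovasz} and 3-edge-connectivity, every three of its edges form a minimal edge-cut. If $|M_x|\ge4$, two such cuts have symmetric difference an edge-cut of size two, which is impossible. Since the branches are connected, the third bullet holds, and (2) follows.

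\bigskip
Fix $w$. In the first case of (2), let $L_x$ consist of $v_x$, the edges of $G_x$ at $v_x$, and a random spanning forest of $G_x\setminus v_x$. Otherwise let $L_x$ be a random spanning forest of $G_x$. By (1) and \ref{basic}, we can take these forests to have stretch $D_1$. Let $L$ be the union of the graphs $L_x$. Then $\E\,\dist_L(u,v)\le D_1w(uv)$ for every edge $uv$ of $G$. We will show that $L$ is always a minor of a doubled tree.

Let $M$ be a set of pairs of vertices of a graph $J$. Say that $(J,M)$ is {\em tame} if some doubled tree has disjoint connected sets $B_v$ $(v\in V(J))$, such that $B_u,B_v$ are joined by an edge whenever $uv\in E(J)$, and by a rung whenever $\{u,v\}\in M$. Tameness is preserved when we delete an edge of $J$, or contract one whose ends are not a pair in $M$. It is preserved when we add a leaf to $J$, by adding a leaf to the underlying tree. It is also preserved when we subdivide an edge of $J$. Indeed, if the edge is represented by a rail, we subdivide the corresponding edge of the underlying tree; and if by a rung, we add a leaf to the underlying tree there, and use both its copies for the new vertex.
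\step{3}{$(L_x,M_x)$ is tame for each $x\in V(\tau_0)$, where we regard the edges of $M_x$ as pairs.}
In the first case of (2), extend $L_x\setminus v_x$ to a tree $R$. Represent $L_x\setminus v_x$ in one copy of $R$ in $R\,\square\, K_2$, and represent $v_x$ by the whole of the other copy.

In the second case, we may assume that $L_x$ is a tree, by adding edges. A tree with four specified vertices can be obtained, by contracting, subdividing and adding leaves, from the six-vertex tree with two vertices of degree three, with its four leaves specified. If the middle edge of this six-vertex tree separates the two vertices of each pair, then the tree is $P_3\,\square\, K_2$ with its two end rungs deleted. (Here $P_n$ is the $n$-vertex path.) Otherwise it is obtained from $P_4\,\square\, K_2$ by deleting the two end rungs and one middle rail, and contracting the other two rails on that side. In both cases the end rungs represent $M_x$.

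In the third case, $L_x$ consists of two trees, each with three specified vertices. Each can be obtained by the same operations from $K_{1,3}$ with its leaves specified, so we can start from $K_{1,3}\,\square\, K_2$. Thus (3) holds.

\bigskip
Suppose that $(J,M)$ and $(J',M')$ are tame, and $V(J)\cap V(J')$ is a pair in $M\cap M'$. Then $(J\cup J',M\cup M')$ is tame: identify the two rungs that represent this pair, first exchanging the two copies in one doubled tree if necessary. Applying this along the edges of $\tau_0$ shows that $L$ is a minor of a doubled tree. By \ref{doubled} and \ref{basic}, $\str(G,w)\le19D_1$. This completes the proof of \ref{series}.~\bbox

\section{Assembling the diamond graphs}

A {\em network} is a connected graph $J$ with two distinct {\em terminals}, and with an automorphism that exchanges them. We write $J^2$ for the network formed by two copies of $J$ in series. When the terminals of $J$ are nonadjacent, we write $J\|J$ for two copies in parallel. Taking the two vertices of $N_0$ as the terminals of each diamond graph, we have
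$$N_{d+1}=N_d^2\,\|\,N_d^2.$$

A {\em model} of $J$ in a graph is a family of disjoint connected sets, one for each vertex of $J$, such that the sets for adjacent vertices are joined by an edge. The graph {\em contains $J$ at $s,t$} if there is a model in which the sets for the two terminals contain $s$ and $t$ respectively. It is {\em $J$-rich} if it is 2-connected and contains $J$ at every two distinct vertices. A link whose core is $J$-rich contains $J$ at its ends.

\begin{thm}\label{richseries}
If all cores are $J$-rich, then every necklace is $J^2$-rich.
\end{thm}
\Proof
A necklace is 2-connected. Let it be obtained from a cycle $C$ using cores $K_1,K_2,K_3$, and call the two vertices of $K_i$ in $C$ its {\em attachments}. Let $s,t$ be distinct vertices of the necklace. It is enough to find a subgraph that is obtained from a path between $s,t$ by replacing two edges by cores.

If $s,t$ lie in the same core, say $K_1$, take two disjoint paths of $K_1$ from $\{s,t\}$ to its attachments, and continue round the necklace through $K_2,K_3$. So we may assume that no core contains both. If $s,t\in V(C)$, then one of the two paths of $C$ between them contains two of the replaced edges, as required.

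Thus we may assume that $s\in V(K_1)\setminus V(C)$ and $t\notin V(K_1)$. If $t\notin V(C)$, say $t\in V(K_2)$, use in place of $K_2$ a path of $K_2$ through $t$ between its attachments. Now $t$ lies on the cycle, and some core other than $K_1$ remains. So one of the two arcs from $K_1$ to $t$ passes through a core. This arc together with $K_1$ gives the required subgraph, and completes the proof of \ref{richseries}.~\bbox

\begin{thm}\label{richparallel}
Let the terminals of $J$ be nonadjacent. If all cores are $J^2$-rich, then every theta is $(J\|J)$-rich.
\end{thm}
\Proof
A theta is 2-connected. Let its links be $L_1,L_2,L_3$, with ends $a,b$. Each $L_i$ contains $J^2$, and hence $J$, at $a,b$; and each is 2-connected once $a,b$ are made adjacent. Let $s,t$ be distinct vertices of the theta. If they lie in the same link, say $L_1$, join them to $a,b$ by two disjoint paths of $L_1$, and take a copy of $J$ from each of $L_2,L_3$.

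So we may assume that $s,t$ lie in the interiors of $L_1,L_2$ respectively. Take a model of $J^2$ in $L_1$ at $a,b$, and enlarge its sets until they cover $V(L_1)$. By the symmetry between $a$ and $b$, we may assume that $s$ lies in a set belonging to the copy of $J$ at $a$. Merge all the sets of that copy. This gives a model of $J$ with $a,s$ in one terminal set and $b$ in the other. Add to the latter a path of $L_2\setminus a$ from $t$ to $b$, and take a second copy of $J$ from $L_3$. This completes the proof of \ref{richparallel}.~\bbox

\noindent{\bf Proof of \ref{main}.}\ \
Fix a series-parallel graph $H$. Call a network $J$ {\em good} if $\str(G)$ is bounded over all graphs $G$ with no $H$ minor and no $J$-rich subgraph. Every cycle is $N_0$-rich, and forests have stretch one, so $N_0$ is good.

If $J$ is good, then so is $J^2$. To see this, let $G$ have no $H$ minor and no $J^2$-rich subgraph, and take its $J$-rich subgraphs as the cores. There is no necklace, by \ref{richseries}, and so \ref{series} bounds $\str(G)$. In the same way, by \ref{richparallel} and \ref{parallel}, if $J^2$ is good and the terminals of $J$ are nonadjacent, then $J\|J$ is good. Thus if $N_d$ is good, then so are $N_d^2$, $(N_d^2)^2$ and $N_d^2\|N_d^2=N_{d+1}$, in turn. Hence every $N_d$ is good.

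Finally, $H$ is a subgraph of a graph that is built from an edge by repeatedly adding a vertex adjacent to both ends of an existing edge. One such step turns a minor of $N_d$ into a minor of $N_{d+1}$, so $H$ is a minor of $N_d$ for some $d$. A graph with no $H$ minor therefore has no $N_d$-rich subgraph. Since $N_d$ is good, this completes the proof of \ref{main}.~\bbox

\end{document}
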